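\documentclass{amsproc}

\newtheorem{Theorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\CC}{{\mathcal C}}
\newcommand{\sgn}{{\rm sgn}}

\begin{document}

\title[Algebraic convex surfaces with Bernoulli geodesic flow]
{Real algebraic convex surfaces with Bernoulli geodesic flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
It is shown that there are real algebraic convex surfaces, of curvature
arbitrarily close to $1$, whose geodesic flows are Bernoulli, and that the
Bernoulli property holds on a submanifold of finite codimension in the space
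of positively curved metrics on the two-sphere.
\end{abstract}

\maketitle

\section{Introduction}
Let $g_0$ be the round metric of curvature $1$ on $S^2$, and $\mathcal M$
the space of $C^\infty$ metrics of positive curvature on $S^2$.
Call a metric {\em Bernoulli} if its geodesic flow is Bernoulli, and so
ergodic, for the Liouville measure, with nonzero transverse Lyapunov exponents
almost everywhere.

In \cite{D}, V. Donnay found $C^\infty$ metrics on $S^2$ with ergodic geodesic
flow. K. Burns and M. Gerber \cite{BG} then obtained real analytic ones, and
Burns and Donnay \cite{BD} obtained surfaces in $\R^3$. All of these have
regions of negative curvature. Donnay asked whether a convex surface can have
an ergodic geodesic flow; see also \cite{KW} and \cite[Question 8.1.1]{BM}.
Metrics in $\mathcal M$ of positive Liouville entropy were given by Liu, Liu,
Ures and Zhang \cite{LLUZ} and by A. Clarke \cite{C}. Very recently H. Chen and
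B. Yang \cite{CY} answered the question in the smooth category.

\begin{theorem}[\cite{CY}] \label{tcy}
The space $\mathcal M$ contains a Bernoulli metric.
\end{theorem}

As far as we know, the question has remained open for analytic convex surfaces.
It does not follow from Theorem \ref{tcy} by approximation. The return map of
\cite{CY} has contact of infinite order with a rotation along a closed
geodesic, and an arbitrarily small perturbation can create KAM tori there.
We answer the analytic question, even with polynomials and with curvature as
pinched as one likes.

\begin{Theorem} \label{t1}
Let $\varepsilon>0$. There is a polynomial $\varphi$ on $\R^3$ with
$\norm{\varphi}_{C^2(S^2)}<\varepsilon$ such that $e^{2\varphi}g_0$ is
Bernoulli. There is also a polynomial on $\R^3$ whose real zero set is a
nonsingular closed convex surface, with curvature in
$(1-\varepsilon,1+\varepsilon)$, whose induced metric is Bernoulli.
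\end{Theorem}

The reason is that ergodicity can be made to depend on finitely many conditions.

\begin{Theorem} \label{t2}
Let $\varepsilon>0$. There are $g=e^{2\varphi}g_0\in\mathcal M$ with
$\norm{\varphi}_{C^2}<\varepsilon$, integers $m$ and $d$, a $C^m$ neighbourhood
$\mathcal U$ of $g$ in $\mathcal M$, and a $C^1$ submersion
$J:\mathcal U\to\R^d$ with $J(g)=0$, such that every metric in $J^{-1}(0)$ is
Bernoulli.
\end{Theorem}

The proof does not use Theorem \ref{tcy}. We build a Reeb flow with a cone field
which degenerates only along finitely many closed orbits, and only to finite
order. Then we realize it as a geodesic flow.

Several ideas are borrowed. Slowing down a hyperbolic map at its singular points
is due to A. Katok \cite{K} and to Gerber and Katok \cite{GeK}. Reaching the
analytic category by fixing finitely many jets is the method of \cite{Ge} and
\cite{BG}, and the control of the jets is that of \cite{KT}. Nash--Moser
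realization on the sphere goes back to V. Guillemin \cite{Gu} and is used in
\cite{LLUZ,C,CY}; we need a version with smallness only in $H^\sigma$,
$\sigma>7/2$. Prescribed dynamics is produced by iterating a map close to the
identity in \cite{BT,BGH}, and a resonant perturbation of a slow flow of
constant period also occurs in \cite{CY}.

\section{Preliminaries}
2.1. \ \ Let $Y$ be the unit cotangent bundle of $g_0$, $\lambda_0$ its
Liouville form, and $\iota$ the reversal of covectors. The words {\em even} and
{\em odd}, for functions on $Y$, refer to $\iota$. Radial projection identifies
the unit cotangent bundle of any metric with $Y$. Let $X_0$ be the geodesic field
of $g_0$, $V$ the generator of the rotation of the fibres, and $X_1=[V,X_0]$.
The geodesic field of $e^{2\varphi}g_0$ is the Reeb field of
$e^\varphi\lambda_0$, namely
$$
X_\varphi=e^{-\varphi}\bigl(X_0+(X_1\varphi)V\bigr).
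$$

The group $SO(3)$ acts simply transitively on $Y$, commuting with $X_0,X_1,V$
and $\iota$. Let $D_1,D_2,D_3$ be its standard generators. Denote by
$\norm{\cdot}_s$ the $H^s$ norm defined by $-\sum D_i^2$, and by $S_N$ the
spectral projection of this operator on $[0,N^2]$. It commutes with $V$ and
$\iota$. If $u=S_Nu$, then $u$ has Fourier degree at most $N$ along the fibres, and
\begin{equation} \label{bern}
\norm{u}_{C^m}\leq C_mN^{m+3/2}\norm{u}_0 .
\end{equation}
If moreover $u$ is a function on $S^2$, then $3/2$ can be replaced by $1$.

We use Pesin's stable manifold and absolute continuity theorems \cite{BP}, and
two more results. An ergodic Reeb flow with nonzero transverse exponents is
Bernoulli \cite[Theorem 3.6]{KB}. Every $g\in\mathcal M$ is induced by a
$C^\infty$ embedding onto a convex surface in $\R^3$ \cite{N}.

\bigskip
2.2. \ \ Write $u=\sum u_k$ with $Vu_k=iku_k$. By \cite{GK},
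$X_\varphi=\eta_++\eta_-$, where $\eta_\pm=\frac12(X_\varphi\mp i[V,X_\varphi])$
are elliptic operators from degree $k$ to degree $k\pm1$. For the $L^2$ norm
$\norm{\cdot}$ of the Liouville measure we have $\eta_+^*=-\eta_-$ and
\begin{equation} \label{gk}
\norm{\eta_-u_k}^2=\norm{\eta_+u_k}^2+\tfrac k2(Ku_k,u_k),
\end{equation}
where $K$ is the curvature. Fix $\varepsilon_0>0$ such that
$\norm{\varphi}_{C^2}\leq\varepsilon_0$ implies $1/2\leq K\leq2$.
The next lemma comes from summing (\ref{gk}) with weights, as in \cite{PS}.
A related stability estimate is in \cite{BLP}.

\begin{lemma} \label{llin}
Let $M\geq2$, $\norm{\varphi}_{C^2}\leq\varepsilon_0$ and
$\norm{\varphi}_{C^{j+2}}\leq A_jM^j$ for all $j$. Let $e=S_Me$ be real and even.
Then there are a real odd $v\in C^\infty(Y)$ and $f\in C^\infty(S^2)$ with
$X_\varphi v=f-e$ and
$$
\norm{v}_0+M^{-1/2}\norm{f}_0\leq C\norm{e}_0,\qquad
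\norm{v}_m+M^{-1}\norm{f}_m\leq C_mM^m\norm{e}_0 .
$$
Here $C$ is absolute, and $C_m$ depends only on $m$ and the $A_j$.
\end{lemma}

{\sc Proof}. Let $n$ be the largest even integer $\leq M$. We look for
$v_1,v_3,\dots,v_{n-1}$ such that, with $v_{n+1}=0$,
\begin{equation} \label{sys}
\eta_+v_{k-1}+\eta_-v_{k+1}=-e_k,\qquad k=2,4,\dots,n.
\end{equation}
Up to sign the adjoint system sends $(u_2,\dots,u_n)$ to the functions
$h_{k-1}=\eta_+u_{k-2}+\eta_-u_k$, where $u_0=0$. By (\ref{gk}) and the
Cauchy--Schwarz inequality,
$$
\frac{\norm{\eta_+u_k}^2}{k}+\frac{\norm{u_k}^2}{4}
\leq\frac{\norm{\eta_-u_k}^2}{k}
\leq\frac{\norm{\eta_+u_{k-2}}^2}{k-2}+\frac{\norm{h_{k-1}}^2}{2},
$$
the first term on the right being absent for $k=2$. Summing gives
$\sum\norm{u_k}^2\leq2\sum\norm{h_{k-1}}^2$. By duality (\ref{sys}) has a
solution of norm at most $\sqrt2\norm e$. It is smooth by the ellipticity of
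$\eta_+$, starting from $k=n$. Put $v_{-j}=\overline{v_j}$ and
$f=e_0+(X_\varphi v)_0$.

Let $\Pi$ remove the term of degree $0$. For {\em any} smooth real odd $v$ of
degree less than $n$, put $y=\Pi X_\varphi v$. For $j\geq1$ we have
$$
\norm{\eta_+v_j}\leq\norm{y_{j+1}}+\norm{\eta_-v_{j+2}},\qquad
\norm{\eta_-v_j}^2\leq\norm{\eta_+v_j}^2+j\norm{v_j}^2 .
$$
Downward induction on $j$ gives
$$
\norm{\eta_\pm v_j}\leq\sum_{k>j}\norm{y_k}
+\Bigl(\sum_{i\geq j}i\norm{v_i}^2\Bigr)^{1/2}\leq M^{1/2}(\norm y+\norm v).
$$
The case $j=1$ bounds $\norm f_0$. Summing the squares over $j$ we also get
$$
\norm v_1\leq CM(\norm{\Pi X_\varphi v}_0+\norm v_0).
$$
Apply this to $D^\alpha v$, where $v$ is our solution and $D^\alpha$ is a product
of $m$ of the $D_i$. The commutator of $D^\alpha$ with
$e^\varphi X_\varphi$ is a sum of terms $(D^\beta X_1\varphi)VD^{\alpha-\beta}$
with $\abs\beta\geq1$. Here $\abs{D^\beta X_1\varphi}\leq CM^{\abs\beta-1}$, and
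$V$ costs at most a factor $M$. Hence
$$
\norm v_{m+1}\leq C_mM\Bigl(M^m\norm e_0+\sum_{j=0}^mM^j\norm v_{m-j}\Bigr).
$$
The bound for $\norm v_m$ follows by induction, and that for $\norm f_m$ from the
equation. \qed

\bigskip
2.3. \ \ We can now realize contact forms by metrics.

\begin{proposition} \label{preal}
Given $\sigma>7/2$ and $\varepsilon>0$, there is $\delta>0$ with the following
property. If $w\in C^\infty(Y)$ is even and $\norm w_\sigma<\delta$, then
$\Psi^*(e^w\lambda_0)=e^\varphi\lambda_0$ for some $C^\infty$ diffeomorphism
$\Psi$ and some $\varphi\in C^\infty(S^2)$ with $\norm\varphi_{C^2}<\varepsilon$.
\end{proposition}

{\sc Proof}. Fix $a\in(7/2,\sigma)$. Take $b>0$ so small that $(1+b)a\leq\sigma$
and $\gamma=a-\frac72(1+b)>ab$. For a large $N_0$ put $N_{n+1}=N_n^{1+b}$,
$M_n=N_n^{1+b/2}$ and $w_n=S_{N_n}w$. We construct $\varphi_n$ and
contactomorphisms $\Psi_n$ commuting with $\iota$, starting from $\varphi_0=0$ and
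$\Psi_0={\rm id}$. Define the even function $e_n$ by
$$
\Psi_n^*(e^{w_n}\lambda_0)=e^{\varphi_n+e_n}\lambda_0,
$$
and put $\epsilon_n=\norm{e_n}_0$. We show by induction that
$\epsilon_n\leq N_n^{-a}$. This holds for $n=0$ if $\delta\leq N_0^{-a}$.

Apply Lemma \ref{llin} to $\varphi_n$, $M_n$ and $e'=S_{M_n}e_n$, getting $v$ and
$f$. Put $f_n=S_{N_{n+1}}f$ and $u_n=S_{N_{n+1}}(e^{-\varphi_n}v)$. Let $Z_n$ be
the contact field with $\lambda_0(Z_n)=u_n$. Its flow $\Phi^t$ commutes with
$\iota$, because $u_n$ is odd. Define $\varphi_{n+1}=\varphi_n+f_n$ and
$\Psi_{n+1}=\Psi_n\Phi^1$. By (\ref{bern}),
\begin{equation} \label{step}
\norm{f_n}_{C^{m+2}}+\norm{Z_n}_{C^{m+1}}\leq C_mN_{n+1}^{m+7/2}\epsilon_n
\leq C_mN_{n+1}^mN_n^{-\gamma}.
\end{equation}
These constants involve only the absolute constant of Lemma \ref{llin}.

Take $N_0$ large. Summing (\ref{step}) over the earlier steps gives
$\norm{\varphi_n}_{C^2}<\frac12\min(\varepsilon,\varepsilon_0)$ and
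$\norm{\varphi_n}_{C^{m+2}}\leq C_mN_n^m$, so the lemma applies uniformly in $n$.
The map $\Psi_n$ is the flow of a time dependent field whose $C^1$ norm has
integral at most $1$, and whose $C^{m+1}$ norm has integral at most $C_mN_n^m$.
By Gronwall's inequality and the Fa\`a di Bruno formula,
$\norm{\Psi_n^{\pm1}}_{C^{m+1}}\leq C_mN_n^m$. Since
$\norm{w_n}_{C^m}\leq C_mN_n^m$, the definition of $e_n$ gives
$\norm{e_n}_{C^m}\leq C_mN_n^m$. Therefore $\norm{e_n-e'}_0\leq C_AN_n^{-A}$ for
every $A$.

The Lie derivative of $e^{\varphi_n}\lambda_0$ along $Z_n$ is this form
multiplied by
$$
X_{\varphi_n}(e^{\varphi_n}u_n)=f_n-e'+r_n .
$$
The higher estimates of Lemma \ref{llin} give $\norm{r_n}_0\leq C_AN_n^{-A}$ for
every $A$. Thus
\begin{align*}
e_{n+1}={}&(w_{n+1}-w_n)\circ\Psi_{n+1}+(e_n-e')\circ\Phi^1\\
&+\int_0^1\bigl[(e'\circ\Phi^1-e'\circ\Phi^t)+(f_n\circ\Phi^t-f_n)
+r_n\circ\Phi^t\bigr]\,dt .
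\end{align*}
All the Jacobians are bounded above and below. The two differences in the
integral have $L^2$ norm at most
$$
C\norm{Z_n}_0(\norm{e'}_{C^1}+\norm{f_n}_{C^1})
\leq CN_{n+1}\epsilon_n\cdot N_{n+1}^{5/2}\epsilon_n .
$$
Hence
\begin{equation} \label{rec}
\epsilon_{n+1}\leq CN_{n+1}^{7/2}\epsilon_n^2+C\norm{w-w_n}_0+C_AN_n^{-A}.
\end{equation}
We have $\gamma>ab$ and $\norm{w-w_n}_0\leq C\delta N_{n+1}^{-a}$. So the
induction closes if $A=\sigma+1$, $N_0$ is large and $\delta$ is small.

As $w$ is smooth, the last two terms of (\ref{rec}) decay faster than any power
of $N_n$. So a bound $\epsilon_n=O(N_n^{-a'})$ with $a'\geq a$ implies the same
bound with the exponent $2a'/(1+b)-7/2\geq a'+(\gamma-ab)/(1+b)$. Hence
$\epsilon_n$ decays faster than any power of $N_n$. By (\ref{step}), $\varphi_n$
and $\Psi_n^{\pm1}$ converge in $C^\infty$. \qed

\bigskip
2.4. \ \ By a {\em cone} in a plane we mean a nondegenerate closed arc of its
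projective line. For $p=p_1+ip_2$ put $\nu=\abs p^2$ and
$\CC_0=\{dp_1dp_2\geq0\}$. For a positive nondecreasing function $\psi(\nu)$ put
$$
\Xi_\psi=\psi(\nu)\bigl(p_2\,\partial/\partial p_1+p_1\,\partial/\partial p_2\bigr).
$$
This field preserves $dp_1\wedge dp_2/\psi$, and its Hamiltonian is a multiple of
$p_1^2-p_2^2$.

\begin{lemma} \label{lslow}
For $t>0$ the time $t$ map of $\Xi_\psi$ sends $\CC_0$ into its interior. There
is $c=c(t)>0$ such that, in a region where $\psi\leq c$ and
$\nu\psi'\leq2\psi$, this remains true for any map whose $1$-jet, in the
coordinate $\log p$, is within $c\psi$ of that of the time $t$ map.
\end{lemma}

{\sc Proof}. The derivative of $dp_1dp_2$ along the flow is
$$
\psi\,(dp_1^2+dp_2^2)+2\psi'\,(p_1dp_1+p_2dp_2)^2 .
$$
This proves the first claim. In the coordinate $\log p$ the field is $O(\psi)$
in $C^1$, and the form $dp_1dp_2/\nu$ has Lipschitz coefficients. On the image of
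a unit vector of $\CC_0$ this form is at least a fixed multiple of $\psi$, and the
second claim follows. \qed

\medskip
Let $\A=\R/\Z\times\R$, with coordinates $(\zeta,E)$. Put
$r(\zeta,E)=(-\zeta,E)$ and $\tau_\Delta(\zeta,E)=(\zeta+\Delta(E),E)$.

\begin{lemma} \label{lG}
There are an area preserving $C^\infty$ diffeomorphism $G$ of $\A$ with
$rGr=G^{-1}$, two points $o_1,o_2$ in $\{\abs E>3\}$ interchanged by $G$, and a
continuous cone field $\CC$ on $\A\setminus\{o_1,o_2\}$, with the following
properties.

\smallskip
{\rm(a)} For $\pm E$ large, $G$ is the time one map of the Hamiltonian
$H=c_\pm e^{-\abs E}\cos2\pi\zeta$. There is a coordinate $p$, defined up to
sign, with $\nu=e^{-\abs E}$ and with $\arg p$ affine in $\zeta$ of slope $\pi$ or
$-\pi$, in which $\CC=\CC_0$ and the field of $H$ is a positive multiple of
$\Xi_\nu$.

\smallskip
{\rm(b)} Near each $o_i$ there is a coordinate $p$, defined up to sign, for which
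$(\abs p^{2/3},2\arg p)$ are smooth polar coordinates and $\CC=\CC_0$. In these
coordinates $G$ is a positive time map of $\Xi_\psi$, $\psi=\nu^{1/3}$, followed
by the interchange of $p_1$ and $p_2$.

\smallskip
{\rm(c)} Let $\Delta$ be smooth on $\{E\neq0\}$ and integer valued for
$\abs E\geq2$. Suppose that $\sgn(E)\Delta'$ is nonnegative, and at least $1$ for
$0<\abs E\leq1/2$. Then $G\tau_\Delta$ sends $\CC$ into its interior. The tangent
line of the circle $\{E=0\}$ is not in $\CC$, and $G$ sends it into the interior
of $\CC$.

\smallskip
{\rm(d)} There is a smooth function $d(E)$, integer valued for $\abs E\geq1/4$,
such that $G\tau_d^{-1}$ is generated by a Hamiltonian $W^*(s,\zeta,E)$ supported
in the time interval $0.02<s<0.04$. For $\abs E$ large, $W^*=\chi(s)H$ with
$\int\chi=1$.
\end{lemma}

{\sc Proof}. Let $(u,v)$ be coordinates on $\R^2/\Z^2$, and let $P$ be the
quotient by $\pm1$. Take a smooth odd $1$-periodic function $b$ with
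$b(\frac12-u)=b(u)$, such that $b'=-10$ on $[0,\frac14-\frac1{400}]$ and
$-10\leq b'<0$ on $[0,\frac14)$. Write $\epsilon=\sgn\,b'$. Put
$$
\mathcal T(u,v)=(u,v+b(u)),\qquad\rho(u,v)=(-v,u),\qquad
G_0=\mathcal T\rho\mathcal T .
$$
The map $G_0$ acts on $P$ and is reversed by $r(u,v)=(u,-v)$. Of the four corners
of $P$, it fixes $(0,0)$ and $(\frac12,\frac12)$, and it interchanges the other
two, which we call $o_1,o_2$.

Near a corner let $\epsilon'$ be the value of $\epsilon$ at its image, and put
$\mu^2=100-\epsilon\epsilon'$. Use the coordinates $p_1=\mu u$, $p_2=\epsilon v$,
centred at the corner. In them
$$
G_0=\pm\begin{pmatrix}10&\mu\\ \mu&10\end{pmatrix}.
$$
This is a positive time map of $\Xi_1$, followed at $o_1,o_2$ by the interchange
of $p_1$ and $p_2$. Replace $\Xi_1$ by $\Xi_\psi$, where $\psi=1$ outside a tiny
neighbourhood of the corner. Near $\nu=0$ take $\psi=\nu^{1/3}$ at $o_1,o_2$, and
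$\psi=50\pi\nu/\mu$ at the fixed corners. The resulting map $G$ is still reversed
by $r$, and it preserves $100\,du\wedge dv/\psi$.

Give $P$ the smooth structure of (b) at $o_1,o_2$. There the area form is smooth
and nondegenerate, and $p_1^2-p_2^2=\nu\cos(2\arg p)$ is a cubic polynomial. So
$G$ is smooth. Remove the two fixed corners. Near each of them the area form is
$\pm\,d\log\nu\wedge d(\arg p/\pi)$.

Identify the resulting cylinder with $\A$, preserving area and commuting with
$r$, as follows. On the strip $\abs{u-\frac14}\leq0.03$ put $\zeta=v$ and
$E=100(u-\frac14)$. Near the ends put $\abs E=-\log\nu+{\rm const}$, and take
$\zeta=\pm\arg p/\pi$ up to a shift by $1/2$. The constants are determined by the
areas of the two remaining compact annuli. On these annuli extend equivariantly,
and correct the area by Moser's argument. After a rescaling of $p$ this gives (a).

We describe $\CC$ by the slope $\varsigma=dv/du$. Outside the strip
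$\abs E<1/2$ it is $\epsilon\varsigma\in[0,\infty]$, which is $\CC_0$ near the
corners. For $\abs E\leq1/4$ it is $\abs\varsigma\leq11$. In between it is
$\epsilon\varsigma\in[\varsigma_-,\varsigma_+]$, with continuous
$\varsigma_-\in[-11,0]$ and $\varsigma_+\in[11,\infty]$. This gives (b).

Near the corners, (c) follows from Lemma \ref{lslow}. Elsewhere note that
$\epsilon=\sgn\,E$ on the strip, and that $\tau_\Delta$ adds $100\Delta'$ to the
slope. So $\mathcal T\tau_\Delta$ sends $\CC$ into $\abs\varsigma\geq10$. Then
$\rho$ gives $\abs\varsigma\leq1/10$, and $\mathcal T$ gives
$\abs{\varsigma-b'}\leq1/10$, which is interior to $\CC$. The tangent of
$\{E=0\}$ has $\varsigma=\infty$ and is treated in the same way.

For (d), extend $H$ smoothly over $\A$ and let $\Phi_H$ be its time one map. Then
$\Phi_H^{-1}G$ has compact support. By the theorems of Smale and Moser, the group
of compactly supported area preserving diffeomorphisms of $\A$ has
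$\pi_0=\Z$, generated by a Dehn twist. In its identity component the Hamiltonian
diffeomorphisms are those of zero flux \cite[Chapter 10]{MS}. We can choose the
end values and the integral of $d$ so that $\Phi_H^{-1}G\tau_d^{-1}$ is isotopic
to the identity with zero flux. Concatenate a Hamiltonian for it with $H$. \qed

\section{The set of finite codimension}
Here we define a class $B$ of vector fields whose Reeb members are Bernoulli. We
then reduce both theorems to finding one geodesic flow which is stably in $B$, in
a conditional sense.

\begin{definition} \label{d1}
A nonsingular $C^\infty$ vector field on $Y$ belongs to $B$ if there are an
embedded transverse surface $\Sigma$, not necessarily closed, and a continuous
cone field $\CC$ on $\Sigma$ with the following properties.

\smallskip
(\ref{d1}.a) All but finitely many orbits meet $\Sigma$.

\smallskip
(\ref{d1}.b) Let $\CC'$ be the closure, in the projectivized tangent bundle of
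$\Sigma$, of the images of $\CC$ under all the holonomies of positive time from
$\Sigma$ to $\Sigma$. Then $\CC'$ lies in the interior of $\CC$.

\smallskip
(\ref{d1}.c) Any two components of $\Sigma$ are joined by a chain of components
in which consecutive ones are met by a common orbit.
\end{definition}

The class $B$ is invariant under conjugacy and time change.

\begin{lemma} \label{lerg}
A Reeb flow in $B$ is Bernoulli, with nonzero transverse exponents.
\end{lemma}

{\sc Proof}. This is the argument of Katok and Burns \cite[\S4]{KB}, which we
recall for our noncompact section. Let $\alpha$ be the contact form and $\Phi^t$
the flow. Put $Q(v)=v_1v_2$ in frames of $d\alpha$-area one in which
$\CC=\{v_1v_2\geq0\}$. Up to sign a holonomy has a matrix
$A=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ with positive
entries and determinant one. So
$$
Q(Av)-Q(v)=ac\,v_1^2+2bc\,v_1v_2+bd\,v_2^2
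$$
is positive definite, and $Q(Av)\geq(1+2bc)Q(v)$ on $\CC$. Apply the ergodic
theorem to the first return to a compact disc in $\Sigma$, which has finite mean
return time. It follows that almost everywhere the exponents are nonzero, with the
unstable line interior to $\CC$ and the stable line outside $\CC$.

Fix a point of $\Sigma$ and a flow box $D\times(-t_0,t_0)$ around it. Take the
disc $D$ small compared with $t_0$, and so small that $\CC'$ and the complement of
$\CC$ lie, over $D$, in two disjoint constant cones.

For almost every $z\in D$, the backward orbit returns at times $-t_j\to-\infty$ to
a compact Pesin set in $\Sigma$. Hence there are arcs $\gamma_j$ of the strong
unstable curve, of bounded length and centred at $\Phi^{-t_j}z$, whose projections
to $\Sigma$ are tangent to $\CC$ and have $\int\sqrt Q\geq c>0$ on each side of
the centre. The arcs $\Phi^{t_j}\gamma_j$ exhaust $W^u(z)$. So, inside the box,
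$W^u(z)$ projects to curves tangent to $\CC'$.

Suppose that one half of $W^u(z)$ stays in the box. Its projection is then a
Lipschitz graph, of finite length. The integral $\int\sqrt Q$ over the
corresponding half of $\gamma_j$ is an integral over part of this graph. Its
integrand is dominated by $\sqrt Q$, since holonomies increase $Q$. It also tends
to $0$ pointwise, since unstable vectors contract in the past. This contradicts
$c>0$. So both halves leave the box. They leave through
$\partial D\times(-t_0,t_0)$, because they are Legendrian and $D$ is small. The
same argument, with $-Q$ and reversed time, applies to stable curves.

Therefore, for almost all points of a smaller disc $D_0$, the projected stable and
unstable curves cross $D$, and every such stable curve meets every such unstable
curve. By absolute continuity and Hopf's argument, the Birkhoff averages of a
continuous function are almost everywhere constant on $D_0$. They are then almost
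everywhere constant on each component of $\Sigma$, and on $Y$ by (\ref{d1}.c) and
(\ref{d1}.a). The flow is thus ergodic, and so Bernoulli by 2.1. \qed

\begin{definition} \label{d2}
A vector field $X$ is {\em conditionally stable} if there are a finite union
$\Gamma$ of closed orbits, $k\geq1$ and $\delta>0$ such that $B$ contains every
$C^\infty$ field $X'$ which satisfies $\norm{X'-X}_{C^k}<\delta$ and has the same
$k$-jet as $X$ at each point of $\Gamma$.
\end{definition}

\begin{lemma} \label{ljet}
Suppose that the geodesic field of $g\in\mathcal M$ is conditionally stable. Then
there are $m,d,\mathcal U$ and $J$ as in Theorem \ref{t2}. Moreover, for any
definite symmetric $2$-tensor $h$, the differential $dJ(g)$ is onto already on the
variations $uh$, $u\in C^\infty(S^2)$.
\end{lemma}

{\sc Proof}. We may enlarge $\Gamma$ so that it is $\iota$-invariant. Choose one
prime orbit $\gamma$ from each pair $\{\gamma,\iota\gamma\}$, and a short curve in
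$S^2$ transverse to that geodesic. For $g'$ near $g$, parametrize the unit
covectors over the curve by their position and their tangential momentum. In these
coordinates $z$, centred at $\gamma$, the Poincar\'e map $P_{g'}$ preserves the
standard area. Let $J(g')$ be the collection of the $k$-jets at $0$ of these maps,
read in a chart of the manifold of jets of area preserving maps, with $J(g)=0$.
It is $C^1$ for the $C^m$ topology if $m$ is large.

Suppose that $J(g')=0$. Change time in both flows, by nearby factors, so that the
return times near $\gamma$ are $1$. Let $A(z,t)$ and $A'(z,t)$ be the positions at
time $t$ of the two orbits which start from $z$. Let $b_t$ interpolate linearly
between the identity, for $t\leq1/3$, and $P_{g'}^{-1}P_g$, for $t\geq2/3$. Then
$A(z,t)\mapsto A'(b_t(z),t)$ is a well defined smooth map near $\gamma$. It is
$C^{k+1}$ close to the identity, and $b_t(z)-z=O(\abs z^{k+1})$. Use its conjugate
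by $\iota$ near $\iota\gamma$, and extend these maps to a diffeomorphism of $Y$
close to the identity. After this conjugacy and a time change, the geodesic field
of $g'$ satisfies the conditions of Definition \ref{d2}. By Lemma \ref{lerg},
$g'$ is Bernoulli.

Now consider a variation $uh$ supported away from the transverse curves. The first
variation of $P_g$ is $DP_g$ applied to the Hamiltonian field of
$$
z\longmapsto\pm\frac12\int(uh)(\dot\gamma_z,\dot\gamma_z)\,dt,
$$
where $\gamma_z$ is the geodesic from $z$ to its return. Choose a short arc of
$\gamma$ which contains no multiple point of the geodesics of $\Gamma$. In Fermi
coordinates $(t,y)$ along it, take $u=a(t)y^j$ near $y=0$, with $1\leq j\leq k+1$.
The Hamiltonian is
$$
\pm\frac12\int a(t)\,h(\dot\gamma,\dot\gamma)\,\ell_t(z)^j\,dt+O(\abs z^{j+1}),
$$
where $\ell_t(z)$ is the value at $t$ of the normal Jacobi field determined by $z$.
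Since the Wronskian is nonzero, the kernel of $\ell_t$ turns strictly
monotonically. So the $\ell_t^j$ span the homogeneous polynomials of degree $j$.
We thus obtain all the Hamiltonian $k$-jets at $\gamma$, without affecting the
other geodesics. Hence $dJ(g)$ is onto, and we shrink $\mathcal U$ to make $J$ a
submersion. \qed

\begin{lemma} \label{lpoly}
Suppose that $g=e^{2\varphi}g_0\in\mathcal M$ has a conditionally stable geodesic
field and satisfies $\norm\varphi_{C^2}<\varepsilon$ and $\abs{K-1}<\varepsilon$.
Then the conclusions of Theorem \ref{t1} hold.
\end{lemma}

{\sc Proof}. By Lemma \ref{ljet} with $h=g$, and the density of polynomials, there
are polynomials $f_1,\dots,f_d$ such that
$$
c\longmapsto J\bigl(e^{2(\varphi+\sum c_if_i)}g_0\bigr)
$$
has invertible derivative at $0$. Replace $\varphi$ by polynomials $\varphi_j$
tending to it in $C^m$. The new maps converge in $C^1$ near $0$, so they have
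zeros $c^{(j)}\to0$. This proves the first assertion.

Next realize $g$ on a convex surface inside the open ball $\abs x<\rho$. Write it
as the regular zero set of a smooth function $f$ on $\R^3$ which is positive
outside the surface. The zero set in the ball of a nearby function is a normal
graph, and so carries a metric near $g$. A normal displacement $u$ changes the
metric, to first order, by $\pm2u$ times the second fundamental form, which is
definite. So again there are polynomials $f_1,\dots,f_d$ for which $J$ has
invertible derivative along $f+\sum c_if_i$.

Take polynomials $F_j\to f$ in $C^{m+2}$ on $\abs x\leq3\rho$, and consider
$$
F_j+\sum c_if_i+(\abs x/2\rho)^{2n_j}.
$$
Let $n_j\to\infty$ fast enough. For large $j$ and all small $c$ this polynomial
is positive on $\abs x\geq\rho$, while its last term tends to $0$ in $C^{m+2}$ on
$\abs x\leq\rho$. As before, we can solve $J=0$ with $c^{(j)}\to0$. \qed

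\section{Proof}
By Proposition \ref{preal} and Lemmas \ref{ljet} and \ref{lpoly}, both theorems
follow from the next statement.

\begin{proposition} \label{p1}
Let $\sigma=3.55$. There are even functions $w\in C^\infty(Y)$, with
$\norm w_\sigma$ arbitrarily small, such that the Reeb field of $e^w\lambda_0$ is
conditionally stable.
\end{proposition}

The plan is as follows. We first let the great circles drift slowly, along a flow
with two saddles and four centres whose period is constant except very near the
separatrices. Along each separatrix we insert the map $G$ of Lemma \ref{lG},
spread over many turns of the geodesics. The passages near the saddles supply the
twist required in Lemma \ref{lG}(c). Finally we conjugate by a large twist, which
stretches the separatrices into spirals and makes the perturbation small in
$H^\sigma$.

Put $\lambda=\lambda_0/2\pi$. Its Reeb field $\partial_\theta$ generates a free
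action of $\R/\Z$. The quotient is the sphere $S$ of oriented great circles. It has
coordinates $(x,z)\in\R/\Z\times[-1,1]$ in which $d\lambda=\pm\,dx\wedge dz$, and
$\iota$ covers $(x,z)\mapsto(x+\frac12,-z)$. Functions on $S$ are regarded as
functions on $Y$. Let $L$ be a large integer, and put
$$
R=L^{-3},\qquad n=L^5,\qquad N=L/R=L^4 .
$$
Until Lemma \ref{lstab}, all the implied constants are independent of $L$.

\medskip
(A) {\em The slow flow.} Fix a smooth function $\beta$ on $[0,\infty)$ which
vanishes on $[1,\infty)$ and has $\beta''>0$ on $[0,1)$. Put $a=1-R^2\beta(0)$ and
$A_0=a/4$. Define $\varrho(z)\in[0,1]$ and $\kappa$ by
$$
\abs z=a\sqrt{1-\varrho^2}+R^2\beta(\varrho/R),\qquad
\kappa=\varrho(z)\sin4\pi x .
$$
Where $\varrho\geq R$, $\kappa$ is a linear function on the round sphere with
longitude $4\pi x$ and height $z/a$. Let $d_0$ be the distance to the poles of $S$.
Near a pole, $\varrho/R$ is a smooth function of $(d_0/R)^2$, uniformly in $R$,
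with a simple zero. So $\kappa$ is smooth and $\iota$-invariant, it has
nondegenerate saddles at the poles, and
\begin{equation} \label{dk}
\abs{\nabla^m\kappa}\leq C_m(R+d_0)^{1-m}\qquad(m\geq1).
\end{equation}
The level $\kappa=0$ consists of the meridians $x=i/4$, $i\in\Z/4$. They bound four
lunes, each containing one centre, where $\kappa=\pm1$.

In the upper or lower half of a lune, the area of $\{\abs\kappa>c\}$ is
$$
A(c)=A_0(1-c)+R^2\int_0^{1/4}\beta\Bigl(\frac{c}{R\sin4\pi x}\Bigr)dx .
$$
The Hamiltonian flow of $\kappa$ goes from the equator back to the equator in time
$T(\kappa)=-A'(\abs\kappa)$. Hence $T\geq A_0$, and $T=A_0$ for
$\abs\kappa\geq R$. Moreover
\begin{equation} \label{twist}
-\sgn(\kappa)T'\geq0,\qquad
-\sgn(\kappa)T'\geq c_*>0\ \ \mbox{for}\ \ 0<\abs\kappa\leq3R/4 .
\end{equation}

The unit covectors at the north pole of $S^2$ form an $\iota$-invariant Legendrian
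circle over the equator of $S$. Its part over $\abs{x-i/4}<1/8$ is parametrized by
$\kappa\in(-1,1)$. Let $\partial_s$ be the contact field with
$\lambda(\partial_s)=\kappa$. It preserves $\lambda$ and $\kappa$, and commutes
with $\partial_\theta$. Flowing this arc by the two fields gives the {\em $i$-th
chart} $(\theta,s,\kappa)$, in which
$$
\lambda=d\theta+\kappa\,ds .
$$
The map $\iota$ sends the $i$-th chart to the $(i+2)$-nd by
$(\theta,s,\kappa)\mapsto(-\theta,-s,\kappa)$. Call $\{\abs s\leq1/16\}$ the
{\em $i$-th box}. The four boxes are disjoint and lie over $\abs z\leq3/4$.

For one sign of $\kappa$ the flow of $\partial_s$ leads from the $i$-th chart to
the $(i+1)$-st, and for the other sign to the $(i-1)$-st. The change of coordinates
is $s\mapsto s-T(\kappa)$, $\theta\mapsto\theta+\Theta(\kappa)$. Comparing the
expressions of $\lambda$ gives $\Theta'=\kappa T'$. Over a centre
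$\partial_s=\pm\partial_\theta$, and so $\Theta=\pm A_0$ for $\pm\kappa\geq R$.

\medskip
(B) {\em The contact form.} Put $q=1+n/A_0$, which is of order $L^5$. Fix a smooth
convex function $W^0(E)$ with $W^0=0$ for $E\leq1/4$ and $\dot W^0=2$ for
$E\geq1/2$, where the dot means $d/dE$. In each chart put
$$
\zeta=(q-\dot W^0(E))s-\theta\in\R/\Z .
$$
Given a function $W^1(s,\zeta,E)$, vanishing outside the boxes, define a function
$E$ and a contact form $\alpha$ on $Y$ by
\begin{equation} \label{defE}
(q+\kappa)E=q\kappa/R+W^0(E)+W^1(s,\zeta,E),\qquad\alpha=(1-RE/q)\lambda .
\end{equation}
For our $W^1$ the $E$-derivative of the right side is $O(q/L)$. So $E$ is well
defined, and $(s,\zeta,E)$ are coordinates. By (\ref{defE}),
$$
\alpha=d\theta+\frac Rq\Bigl(E\,d\zeta-W^1ds+d\bigl(s(E\dot W^0-W^0)\bigr)\Bigr).
$$
Thus the Reeb orbits, parametrized by $s$, obey Hamilton's equations for $W^1$ on
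the cylinder $(\zeta,E)$.

Let $E_0(\kappa)$ be the solution of (\ref{defE}) for $W^1=0$. It vanishes at $0$
and has derivative $(1+o(1))/R$. Put $\Lambda_\pm=\abs{E_0(\pm1)}$. Outside the
boxes the Reeb flow projects to a time change of the flow of $\kappa$. In
particular the fibres over the poles are hyperbolic closed orbits. Their stable
and unstable manifolds first meet the boxes along the circles $\{E=0\}$.

The passage from one box to the next is $\tau_\Delta$, where
$$
\Delta=-(q-\dot W^0)T-\Theta,\qquad
\dot\Delta=\ddot W^0\,T-(q-\dot W^0+\kappa)\,T'\,\frac{d\kappa}{dE}.
$$
Since $qR$ is of order $L^2$, (\ref{twist}) and the choice of $q$ give
\begin{equation} \label{Delta}
\begin{gathered}
\sgn(E)\dot\Delta\geq0,\qquad
\sgn(E)\dot\Delta\geq cL^2\ \ \mbox{for}\ \ 0<\abs E\leq1/2,\\
\Delta=-n\ \ \mbox{for}\ \ \abs E\geq2 .
\end{gathered}
\end{equation}

\medskip
(C) {\em The spirals.} The function $\abs{\partial_zs/\partial_x\kappa}$, taken
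along a meridian $x=i/4$ in the $i$-th chart, is even in $z$ and independent of
$i$. Let $\upsilon(z)$ be even, supported in $\abs z\leq3/4$, with derivatives
bounded uniformly in $L$, and with $\upsilon'$ equal to this function on
$[0.2,0.5]$. On the meridian $\abs z=a\sin(\pi\abs s/A_0)$. So for $i=0,1$ there is
a sign $c_i=\pm1$ with
\begin{equation} \label{spiral}
\partial_zs=c_i\upsilon'\partial_x\kappa\qquad
\mbox{for}\ \ x=i/4,\ \ 0.02\leq s\leq0.04 .
\end{equation}
Also $\partial_xs=0$ there, by symmetry. Let $\Psi$ be the time $L$ map of the
contact field whose Hamiltonian is the odd primitive of $\pm\upsilon$, with the
sign for which $\Psi$ covers $(x,z)\mapsto(x+L\upsilon(z),z)$. It preserves
$\lambda$ and commutes with $\iota$.

\medskip
(D) {\em Insertion of $G$.} Fix a smooth even function $F$, supported in
$[-\frac1{10},\frac1{10}]$, with $F'(j)=j$ for $\abs j\leq\frac1{20}$. Fix bump
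functions $\chi_1,\chi_2$ of integral one, supported in $(0.01,0.02)$ and
$(0.04,0.05)$ respectively. In the boxes $i=0,1$ put
$$
W^1=c_i\bigl(\chi_2(s)-\chi_1(s)\bigr)\frac{q}{LR}F(RE)
+W^*\Bigl(s,\ \zeta+c_i\frac qLF'(RE),\ E\Bigr).
$$
The second term generates the conjugate of $G\tau_d^{-1}$ by a twist, and the first
term undoes this conjugacy. So the passage through these boxes is $G\tau_d^{-1}$.
In the box $i+2$ use $W^1(-s,-\zeta,E)$. Then $E$ is $\iota$-invariant, and the
passage through that box is $r(G\tau_d^{-1})^{-1}r=\tau_d^{-1}G$.

\medskip
(E) {\em The centres.} The definition in (D) has to be changed near the centres,
where the charts are singular. For $\abs\kappa\geq1/6$ the phase $\zeta$ does not
involve $E$, and by (\ref{Delta}) it is well defined all around the lune. In this
region
\begin{equation} \label{far}
E=E_0+W^1/(q+\kappa-\dot W^0),
\end{equation}
and $W^1=\chi(\pm s)H(\zeta,E)$ in the boxes.

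Fix a smooth nonincreasing function $\mu$ on $[0,1]$, equal to $1$ on
$[0,\frac12]$ and to $1-t$ near $t=1$. For $\pm E>0$ put
$$
\varpi=e^{-\abs E}\mu(\abs E/\Lambda_\pm)^n,\qquad
H_L=c_\pm\varpi\cos2\pi\zeta .
$$
Fix an even cutoff $\chi_3(\kappa)$, equal to $0$ for $\abs\kappa\leq1/4$ and to
$1$ for $\abs\kappa\geq1/3$. In (\ref{far}) replace $W^1$, as a function on $Y$, by
\begin{equation} \label{glue}
(1-\chi_3)W^1+\chi_3H_L(\zeta,E_0)/A_0 .
\end{equation}
From now on $E$ and $\alpha$ denote the modified objects. They have the same
symmetry as before. The Reeb orbits still obey Hamilton's equations, for the
function (\ref{glue}) expressed in $(s,\zeta,E)$.

The form $\alpha$ is smooth over the centre $\kappa=\pm1$. Indeed
$Z=(1-\abs\kappa)^{1/2}e^{\pi is/A_0}$ is a smooth coordinate on $S$ there. The
function $\theta_c=\theta\pm s$ is constant on the Legendrian lifts of the radii,
so it is a smooth fibre coordinate. Since $\zeta=ns/A_0-\theta_c$, we have
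$$
(1-\abs\kappa)^ne^{2\pi i\zeta}=Z^{2n}e^{-2\pi i\theta_c}.
$$
Near the centre $H_L(\zeta,E_0)$ is the real part of this, multiplied by a smooth
function of $\kappa$.

Define the even smooth function $w$ by $(\Psi^{-1})^*\alpha=e^w\lambda$.

\begin{lemma} \label{lnorm}
We have $\norm w_\sigma\to0$ as $L\to\infty$.
\end{lemma}

{\sc Proof}. Put $j=RE$ and $u=(j/q)\circ\Psi^{-1}$, so that $w=\log(1-u)$. We
shall show that
\begin{equation} \label{norms}
\norm u_m=O\bigl(q^{-1}(L^m+R^{2-m})+L^{4m-29/2}\bigr),\qquad m=3,4 .
\end{equation}
Then $\norm u_3=O(L^{-2})$ and $\norm u_4=O(L^{3/2})$. Interpolation gives
$\norm u_\sigma=O(L^{-0.075})$, which suffices because $H^\sigma$ is an algebra.

Below, derivatives on $Y$ are taken after composition with $\Psi^{-1}$. This map
preserves the volume and is a rotation of the fibres near the poles. Its
derivatives of order $m$ are $O(L^m)$.

First leave out $W^*$ and the change (E). Then $j$ is a function of $(s,\kappa)$
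satisfying
$$
(q+\kappa)j=q\kappa+RW^0(j/R)+(q/L)\tilde\chi(s)F(j),
$$
where $\tilde\chi$ is a fixed smooth function, and the last term is present only
in the boxes. Outside the layer $0\leq j\leq R$ the function $W^0$ is affine, so the
derivatives of $j$ in $(s,\kappa)$ are bounded. By (\ref{dk}) this gives the first
term of (\ref{norms}). The layer has volume $O(R)$. In it the derivatives of $j$ of
order $m$ in $(s,\kappa)$ are $O(1+R^{1-m}/q)$, while the derivatives of order $l$
of $s$ and $\kappa$ on $Y$ are $O(RN^l)$. So its additional contribution is
\begin{equation} \label{main}
O\bigl(Rq^{-2}N^m\cdot R^{1/2}\bigr)=O(L^{4m-29/2}).
\end{equation}

For $\abs\kappa\geq1/40$, the effect of $W^*$ and of (E) is $O(L^Ce^{-L^3/50})$ in
$C^4$, for some constant $C$. It remains to estimate the effect of $W^*$ for
$\abs\kappa\leq1/40$ and $0.02\leq s\leq0.04$, in the boxes $i=0,1$. Put
$\Omega=(q+\kappa)(E-E_0)$ and
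$$
\zeta_0=q(s+c_i\kappa/L)-\theta .
$$
By (\ref{defE}), the second argument of $W^*$ is
$$
\zeta_0+\frac{c_iq}{L(q+\kappa)}\bigl(R\Omega+RW^0(E_0)-\kappa^2\bigr)
-s\dot W^0(E),
$$
and $\Omega=W^0(E)-W^0(E_0)+W^*$. The right side of this last equation has small
derivative in $\Omega$. By the implicit function theorem, $\Omega$ is a function of
$(s,\kappa,\zeta_0,E_0)$ all of whose derivatives are $O(e^{-\abs{E_0}})$.

The derivatives of order $l$ of $E_0$ on $Y$ are $O(N^l)$. Those of $\zeta_0$ are
$O(qL^l)$, which is $O(N^l)$ for $l\geq2$. For $l=1$ we use the spirals. After
composition with $\Psi^{-1}$, the derivatives of a function on $S$ are given by
$\partial_x$ and $\partial_z-L\upsilon'\partial_x$. By (\ref{spiral}), both of
these send $s+c_i\kappa/L$ to $O(L\abs\kappa+1/L)$. So the first derivatives of
$\zeta_0$ are $O(N(1+\abs{E_0}))$.

Consequently the derivatives of order $m$ of $R\Omega/(q(q+\kappa))$, which is the
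change of $j/q$, are
$$
O\bigl(Rq^{-2}N^m(1+\abs{E_0})^me^{-\abs{E_0}}\bigr).
$$
Since $d\kappa$ is comparable to $R\,dE_0$, their $L^2$ norm is again (\ref{main}).
\qed

\begin{lemma} \label{lstab}
For large $L$ the Reeb field $X$ of $\alpha$ is conditionally stable.
\end{lemma}

{\sc Proof}. Let $\Sigma_i$ be the cylinder $\{s=1/16\}$ of the $i$-th box. It has
coordinates $(\zeta,E)$, with $-\Lambda_-<E<\Lambda_+$. On $\Sigma_2$ and
$\Sigma_3$ compose these coordinates with $\tau_d$, which changes nothing for
$\abs E\geq1/4$. Let $P$ be the return map to the union of the four cylinders. For
$0<\abs{RE}\leq1/5$ it is $G\tau_{\Delta-ld}$, where $l\in\{0,1,2\}$ depends on the
two cylinders. By (\ref{Delta}), Lemma \ref{lG}(c) applies for large $L$.

The copies of $o_1,o_2$ are permuted by $P$. Let $\Gamma$ consist of their orbits
and of the four fibres over the centres. Let $\Sigma$ be the union of the cylinders
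with the copies of $o_1,o_2$ removed. On it take the cone field of Lemma \ref{lG},
except that near the ends the coordinate $p$ of Lemma \ref{lG}(a) is given the
modulus $\varpi^{1/2}$. This changes nothing for $\abs E\leq\Lambda_\pm/2$.

\smallskip
{\em The region $\abs\kappa\geq1/6$.} Regard $\varpi$ as a function of $\abs E$,
and put $\psi=\abs{\varpi'}$ and $\ell=\psi/\varpi$. Then
$$
\ell=1+n\abs{\mu'}/(\Lambda_\pm\mu).
$$
Since $n/\Lambda_\pm^2\to0$, we have $\ell'=o(\ell^2)$ and
$\ell^{(l)}=O(\ell^{l+1})$ for each $l$, as $L\to\infty$. Hence
$\varpi\varpi''/\varpi'^2=1+o(1)$. So $\psi$ is an increasing function of
$\nu=\varpi$, with $\nu\,d\psi/d\nu\leq2\psi$. Also $\psi\to0$ uniformly in this
region. In the coordinate $p$ the field of $H_L$ is a fixed positive multiple of
$\Xi_\psi$.

Use the coordinates $(\zeta,\log\varpi)$, which are affine in $\log p$. By
(\ref{far}), $E-E_0=O(\varpi)$, which is a displacement $O(\psi)$ in these
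coordinates. So the Hamiltonian (\ref{glue}) equals
$$
\hat\chi(s,E)H_L(\zeta,E)+O(\varpi\psi)
$$
in $C^3$, where $\hat\chi$ is a convex combination of $\chi(\pm s)$ and $1/A_0$.
One return takes $s$-time $A_0$, so $\hat\chi$ has integral $1$ over it for every
$E$. The Hamiltonian field is $O(\psi)$ in $C^2$. Therefore $P$ and the time one
map of $H_L$ both equal the identity plus the field of $H_L$, up to $O(\psi^2)$ in
$C^1$. For large $L$ this error is less than half of the one allowed in Lemma
\ref{lslow}. So $P$ sends $\CC$ into its interior wherever it is defined.

\smallskip
Now fix $L$, and let $X'$ be as in Definition \ref{d2}. We choose $k$ large, then
the neighbourhoods below, and finally $\delta$ small. Let $P'$ be the return map of
$X'$. There are four kinds of starting points.

\smallskip
{\em Near a centre.} Let $\rho$ be the distance to its fibre. Then $X'-X$ is
$O(\delta\rho^{k-1})$ in $C^1$. The angle $s$ increases along $X$ at a rate bounded
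below, and so it does along $X'$. Thus $\Sigma$ remains transverse and $P'$ is
defined. In the coordinate $\log p$ we have $P'-P=O(\delta\rho^{k-C})$ in $C^1$,
with $C$ independent of $k$. On the other hand $\psi$ is comparable to
$\rho^{2n-2}$. For large $k$, Lemma \ref{lslow} applies to $P'$.

\smallskip
{\em Near $o_1$ or $o_2$.} These points are permuted by $P'$ as they are by $P$. If
$\rho$ is the distance to the point, then again $P'-P=O(\delta\rho^{k-C})$ in $C^1$
in the coordinate $\log p$. By Lemma \ref{lG}(b), $\psi$ is comparable to $\rho$.
So Lemma \ref{lslow} applies here too.

\smallskip
{\em Near the circle $\{E=0\}$.} This circle lies in the stable manifold of a
hyperbolic closed orbit of $X$, and $\CC$ is uniformly transverse to it. The
inclination lemma holds uniformly under $C^1$ small perturbations. So if the
neighbourhood and $\delta$ are small, an orbit which reaches the next box enters it
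close to the circle $\{E=0\}$ of the unstable manifold. Moreover it carries $\CC$
to lines close to the tangent of that circle. By the last assertion of Lemma
\ref{lG}(c), all these lines arrive at $\Sigma$ in a fixed compact subset of the
interior of $\CC$.

\smallskip
{\em Elsewhere.} The remaining points form a compact set on which the return time
is bounded. There $P'$ is $C^1$ close to $P$, and it sends $\CC$ into a compact
subset of its interior.

\smallskip
In the first two cases, the starting points whose images lie in a given compact
subset of $\Sigma$ stay away from $\Gamma$. So the four cases together give
(\ref{d1}.b).

Outside small neighbourhoods of the two hyperbolic orbits, every point not on
$\Gamma$ reaches $\Sigma$ in bounded positive or negative time. Every orbit of $X'$
leaves those neighbourhoods, except the continuations of the two hyperbolic orbits.
This gives (\ref{d1}.a). Each punctured cylinder is connected, and some orbit leads
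from $\Sigma_i$ to $\Sigma_{i+1}$, which gives (\ref{d1}.c). Hence $X'\in B$. \qed

\medskip
The Reeb field of $e^w\lambda_0$ is conjugate to a constant multiple of $X$, so it
too is conditionally stable. Lemmas \ref{lnorm} and \ref{lstab} therefore prove
Proposition \ref{p1}, and with it Theorems \ref{t1} and \ref{t2}.

\end{document}
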